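\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ld}{\Lambda}
\newcommand{\cj}{\overline}

\begin{document}

\title[Probabilistic ill-posedness for NLS at positive regularity]
{Probabilistic ill-posedness at positive regularity for the nonlinear Schr\"odinger equations on compact manifolds}
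\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nonlinear Schr\"odinger equation (NLS) on a closed $d$-dimensional manifold with the canonical Gaussian data of regularity $s>0$. On flat tori, the probabilistic local theory covers all such $s$ in every dimension. We show that this fails on general manifolds. On a quotient of $\Sp^{d-1}\times\Sp^1$, and for $0<s<\frac d4-3$, almost surely the equation has a bounded local solution for at most finitely many amplitudes of the data. This holds for every odd power, focusing or defocusing. Since $s>\frac d4$ suffices on every closed manifold, the threshold for the probabilistic Cauchy theory on general manifolds is $\frac d4+O(1)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We are concerned with the Cauchy problem for the nonlinear Schr\"odinger equation (NLS) on a closed, connected, smooth Riemannian manifold $M$ of dimension $d$:
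\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u=\mu|u|^{2k}u,\\
u(0)=u_0,
\end{cases}
\qquad (t,x)\in\R\times M,
\end{equation}
where $k\in\N$, $\mu\in\R$, and $u_0$ is a Gaussian random field.

Random data allow one to solve dispersive equations at regularities where the deterministic theory breaks down. This goes back to Bourgain \cite{BO96} on $\T^2$, and to Burq-Tzvetkov \cite{BT}, who treated the cubic wave equation on an arbitrary compact three-manifold. For NLS, the results known on particular geometries suggest that H\"older continuity of the Gaussian data should be enough, whatever the dimension and the power. Our purpose is to show that this is false, and to find the regularity that is needed, up to an additive constant.

\subsection{NLS on compact manifolds}

The scaling critical regularity for \eqref{NLS} is $s_{\rm crit}=\frac d2-\frac1k$. Following Bourgain's work on tori \cite{BO93}, Burq-G\'erard-Tzvetkov \cite{BGT1} proved local well-posedness on every closed manifold in $H^s(M)$ for $s>\frac d2-\frac1{2k}$. Their solutions belong to $L^q_tL^\infty_x$ for some $q>2k$, and this bound gives uniqueness. The geometry affects the optimal exponent; see \cite{BGT2} for $\Sp^2$. In every case, the deterministic theory requires $\frac d2+O(1)$ derivatives.

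\subsection{The Gaussian initial data}

We normalize the volume of $M$ to be one. Let $\{e_\nu\}_{\nu\ge0}$ be a real orthonormal basis with $-\Delta e_\nu=\Ld_\nu e_\nu$ and $e_0=1$. Let $\{g_\nu\}$ be independent standard complex Gaussians on a complete probability space $(\Omega,\mathcal F,\PP)$. Given $s>0$, we set
\begin{equation}\label{data}
\phi=\sum_{\nu\ge0}\frac{g_\nu}{(1+\Ld_\nu)^{\alpha/2}}\,e_\nu,\qquad \alpha=\frac d2+s.
\end{equation}
The law of $\phi$ does not depend on the basis, and it is invariant under $e^{it\Delta}$. Almost surely, $\phi$ and its linear evolution are of class $H^{s'}\cap C^{s'}$ in space for every $s'<s$.

Deng-Nahmod-Yue \cite{DNY1,DNY3} introduced the probabilistic scaling exponent, which for NLS is $s_{\rm p}=-\frac1{2k}$ in every dimension. In \cite{DNY2}, they proved almost sure local well-posedness of the Wick ordered equation on $\T^d$ for all $s>s_{\rm p}$, provided $(d,k)\ne(1,1)$. See also \cite{NS} for earlier work and \cite{Luo} for non-algebraic powers. On $\Sp^2$, the second Picard iterate is no smoother than the data \cite{BCLST}. Nevertheless, Burq-Camps-Sun-Tzvetkov \cite{BCST1} constructed bounded local solutions to the cubic equation for every $s>0$. For radial data on the three-dimensional ball, they even went below the probabilistic scaling \cite{BCST2}.

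The scaling heuristic is known to have exceptions \cite{DNY3}. However, the obstructions found so far, such as variance blowup \cite{LLOT,OT}, concern data that are only distributions. This leaves a basic question:
\begin{quote}
\emph{Is \eqref{NLS} with the data \eqref{data} almost surely locally well-posed for every $s>0$ on every closed manifold? If not, how much regularity is needed?}
\end{quote}

\subsection{Main results}

Let $n=d-1$ and $\T=\R/2\pi\Z$. Let $R$ be the reflection of $\Sp^n\subset\R^{n+1}$ that changes the sign of the last coordinate. We define
\begin{equation}\label{Md}
M_d=(\Sp^n\times\T)/\iota,\qquad \iota(\theta,x)=(R\theta,x+\pi),
\end{equation}
with the metric induced by the product metric. The isometry $\iota$ has no fixed point, so $M_d$ is a smooth closed manifold.

For $2\le q,r\le\infty$, we set
\[
X^{q,r}_T=C([0,T];L^2(M))\cap L^q([0,T];L^r(M)).
\]
By a solution in $X_T^{q,r}$, we mean an element of this space that satisfies the Duhamel formulation of \eqref{NLS}. Note that $X_T^{q,\infty}\subset X_T^{q,r}$.

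\begin{theorem}\label{THM:1}
Let $k\in\N$, $d\ge13$, $0<s<\frac d4-3$, and $2k<q\le\infty$. There exist $r<\infty$ and $J\in\N$, depending only on $(k,d,s,q)$, such that the following holds almost surely. There are at most $J$ values of $\mu\in\R$ for which \eqref{NLS} on $M_d$, with $u_0=\phi$, has a solution in $X_T^{q,r}$ for some $T>0$.
\end{theorem}

If $u$ solves \eqref{NLS} with $\mu=\pm1$ and $u_0=A\phi$, then $u/A$ solves it with $\mu=\pm A^{2k}$ and $u_0=\phi$. Thus, for a fixed equation, only finitely many amplitudes $A>0$ admit a local solution in $X_T^{q,r}$. By contrast, the usual probabilistic local theories give a solution for all $0<A\le1$ on a single event of full probability; see \cite[Section 1.2]{OT}.

For dyadic $N\geq1$, let $\Pi_N=\mathbf 1_{[0,N^2]}(-\Delta)$, and let $u_N$ be the maximal smooth solution to \eqref{NLS} with $u_0=\Pi_N\phi$.

\begin{corollary}\label{COR}
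In the setting of Theorem \ref{THM:1}, the following statements hold.
\begin{enumerate}
\item[(i)] For each $\mu$ outside a countable deterministic set, almost surely there is no solution in $X_T^{q,r}$ for any $T>0$.
\item[(ii)] Almost surely, for all but at most $J$ values of $\mu$ and for every $T>0$, we have $\|u_N\|_{L^\infty([0,T]\times M_d)}\to\infty$ as $N\to\infty$. The norm is taken to be infinite if $u_N$ does not exist on $[0,T]$.
\end{enumerate}
\end{corollary}

The following complement shows that the coefficient $\frac14$ is optimal.

\begin{theorem}\label{THM:2}
Let $M$ be any closed connected $d$-dimensional manifold, $k\in\N$, $\mu\in\R$, and $s>\frac d4$. Almost surely, there is $T>0$ such that $u_N$ converges uniformly on $[0,T]\times M$ to a solution of \eqref{NLS} with $u_0=\phi$. This solution is unique in $X_T^{2k,\infty}$.
\end{theorem}

Thus, over the class of all closed $d$-manifolds, the threshold for almost sure existence of bounded local solutions lies between $\frac d4-3$ and $\frac d4$. In high dimension, randomization halves the regularity that is required, and does no better. In particular, for each $K$ there is a manifold on which Gaussian data of class $C^K$ are too rough.

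\begin{remark}
In the dispersive blow-up of \cite{BPSS}, the linear evolution is already unbounded. Here it is bounded for all time, and the singularity is created by the nonlinearity. Theorem \ref{THM:1} also differs from the norm inflation on pathological sets in \cite{CG}, since it concerns almost every datum.
\end{remark}

\begin{remark}
We do not exclude unbounded weak solutions. When $\mu>0$ and $s>1$, such solutions can be obtained by compactness from the conservation of energy. We also do not know whether there is any exceptional $\mu\neq0$, and we make no claim that the constants $3$ and $13$ are optimal.
\end{remark}

\subsection{Ingredients of the proof}

Write the linear solution as $g_0+\zeta$, where $g_0$ is the constant mode. The linearization of \eqref{NLS} around a constant couples each mode only to its own conjugate, so its Picard iterates can be computed explicitly. This coupling correlates the high frequencies, and the nonlinearity acquires the mean
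\begin{equation}\label{f}
f(t)=\sum_{\nu\ge1}b(\Ld_\nu)e^{-2it\Ld_\nu}e_\nu^2,\qquad b(\Ld)=\Ld^{-1}(1+\Ld)^{-\alpha}.
\end{equation}
On a homogeneous space, $f$ is constant in space and harmless. On $M_d$, it has a part that concentrates near the equator of $\Sp^n$. This part emits zonal waves, whose $L^2$-norm at frequency $N$ is about $N^{-2s-O(1)}$. These waves are deterministic, so there is no square root cancellation when they focus at the poles, and they gain a factor $N^{d/2-O(1)}$. This accounts for the condition $2s<\frac d2-O(1)$.

We need the focusing to occur within a time $N^{-\delta}$. To see it, we test at a rational time $\pi/Q$ with $Q\sim N^\delta$, where the main term is a product of two Gauss sums. The Carbery-Wright inequality \cite{CW} then turns a lower bound on a mean into an almost sure lower bound on a Picard iterate.

It remains to pass from a Picard iterate to actual solutions. Bejenaru-Tao \cite{BeT} deduced ill-posedness from the behavior of one iterate by varying the amplitude, assuming a convergent expansion in a stronger topology. No such expansion is available for the data \eqref{data}. Instead, we interpolate the hypothetical solutions in $\mu$. If there are enough of them, the iterate must agree with a function in $X_T^{q,r}$ up to an error that vanishes to high order at $t=0$. This is incompatible with focusing at time $N^{-\delta}$.

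Section \ref{SEC:2} collects the basic tools. In Section \ref{SEC:3}, we reduce Theorem \ref{THM:1} to two propositions, which are proved in Sections \ref{SEC:4} and \ref{SEC:5}. Section \ref{SEC:6} contains the proof of Theorem \ref{THM:2}, which follows Bringmann's method of adapted linear evolutions \cite{Bri}.

\section{Preliminary}\label{SEC:2}

\subsection{Notation}

We write $A\les B$ for $A\le CB$, where $C$ does not depend on the dyadic parameter $N$. The letter $c$ denotes a positive constant that depends only on $(d,s)$ and may change from line to line. We set $F(u)=|u|^{2k}u$, denote its real derivatives by $F',F'',\dots$, and define
\[
\I v(t)=-i\int_0^te^{i(t-t')\Delta}v(t')\,dt'.
\]
If $-\Delta e=\Ld e$ and $\tau\in\R$, then
\begin{equation}\label{Duh}
\I(e^{-it\tau}e)=\frac{e^{-it\tau}-e^{-it\Ld}}{\tau-\Ld}\,e.
\end{equation}
Here and below, such quotients are extended by continuity.

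\subsection{Eigenfunction estimates}

We use the Bernstein inequality \cite[Corollary 2.2]{BGT1}: for $\chi\in C_c^\infty(\R)$ and $2\le r\le\infty$,
\begin{equation}\label{Bern}
\|\chi(-N^{-2}\Delta)v\|_{L^\infty(M)}\les N^{d/r}\|v\|_{L^r(M)}.
\end{equation}
In particular, $\sum_{\Ld_\nu\le N^2}e_\nu^2\les N^d$ on $M$.

We now turn to $\Sp^n$, with $n=d-1\ge12$ and the normalized measure. Set
\[
\rho=\tfrac{n-1}2,\qquad E_\ell=\ell(\ell+2\rho),\qquad V(\xi)=(1-\xi^2)_+^{\rho-1}.
\]
Note that $V\in C^2_c(\R)$. The spherical harmonics of degree $\ell$ have eigenvalue $E_\ell$. They form a space of dimension $D_\ell=c\ell^{n-1}(1+O(\ell^{-1}))$, with reproducing kernel $D_\ell P_\ell(\theta\cdot\theta')$. Here $P_\ell$ is the Gegenbauer polynomial of index $\rho$, normalized by $P_\ell(1)=1$. Writing $\theta_{n+1}=\sin\psi$, the normalized zonal harmonics are
\[
Y_m(\theta)=\sqrt{D_m}\,P_m(\sin\psi).
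\]
We recall the following facts from \cite[(7.33.6), (4.10.3), Theorem 8.21.8]{Sz}:
\begin{align}
|P_\ell(\cos\vartheta)|&\les(\ell|\sin\vartheta|)^{-\rho},\label{G1}\\
P_\ell(\cos\vartheta)&=c\int(\cos\vartheta+i\xi\sin\vartheta)^\ell\,V(\xi)\,d\xi,\label{G2}\\
Y_m\cos^\rho\psi&=(-1)^{m/2}c\cos((m+\rho)\psi)+O(m^{-1})\quad\text{for even $m$ and }|\psi|\le\tfrac\pi4.\label{G3}
\end{align}
Since $\theta\cdot R\theta=\cos2\psi=1-2\theta_{n+1}^2$, we can expand
\begin{equation}\label{exp}
D_\ell P_\ell(\theta\cdot R\theta)=\sum_{m\text{ even},\ 0\le m\le2\ell}C_{\ell,m}Y_m(\theta).
\end{equation}
We set $C_{\ell,m}=0$ for $m>2\ell$.

\begin{lemma}\label{LEM:C}
For large $N$, $\frac N8\le\ell\le2N$, and even $m$ with $\frac N4\le m\le3N$, we have
\[
\sqrt{D_m}\,C_{\ell,m}=(-1)^{m/2}c\,\ell^{n-2}m^\rho\,V\Big(\frac m{2\ell}\Big)+O\big(N^{n+\rho-2-\frac14}\big).
\]
\end{lemma}

\begin{proof}
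We have
\[
C_{\ell,m}=cD_\ell\int_{-\pi/2}^{\pi/2}P_\ell(\cos2\psi)\,Y_m\cos^{2\rho}\psi\,d\psi.
\]
By \eqref{G1}, $|Y_m|\cos^\rho\psi\les1$ and $|P_\ell(\cos2\psi)|\cos^\rho\psi\les(N|\psi|)^{-\rho}$. Since $\rho\ge2$, the region $|\psi|>N^{-3/4}$ contributes $O(N^{-5/4})$ to the integral.

Let $v(y)=\int e^{i\xi y}V(\xi)\,d\xi$, so that $|v(y)|\les\min(1,y^{-2})$. For $|\xi|\le1$, the numbers $\cos\vartheta+i\xi\sin\vartheta$ and $e^{i\xi\vartheta}$ have modulus at most one and differ by $O(\vartheta^2)$. Hence \eqref{G2} gives $P_\ell(\cos2\psi)=c\,v(2\ell\psi)+O(\ell\psi^2)$. Together with \eqref{G3}, this shows that for $|\psi|\le N^{-3/4}$ the integrand is
\[
(-1)^{m/2}c\,v(2\ell\psi)\cos(m\psi)+O(N^{-1/2}).
\]
The error contributes $O(N^{-5/4})$ to the integral, and so does extending the main term to all $\psi\in\R$. Finally, Fourier inversion gives
\[
\int_\R v(2\ell\psi)\cos(m\psi)\,d\psi=\frac\pi\ell V\Big(\frac m{2\ell}\Big).
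\]
The lemma follows from the asymptotics of $D_\ell$ and $D_m$.
\end{proof}

\subsection{Summation estimates}

\begin{lemma}\label{LEM:sinc}
Let $\kappa\in\R$. Suppose that $G\in C^2(\R)$ is supported in $\{|y-\kappa|\les N\}$ and satisfies $|G^{(i)}|\le BN^{-i}$ for $i=0,1,2$. Then
\[
\sum_{m\in2\Z}G(m)\,\frac{\sin(\frac\pi2(\kappa-m))}{\kappa-m}=\frac\pi2G(\kappa)+O(BN^{-1}).
\]
\end{lemma}

\begin{proof}
Write $G(y)=G(\kappa)+(y-\kappa)G_1(y)$. The constant $G(\kappa)$ gives the main term, by the partial fraction expansion of $1/\sin$. The other term is
\[
-\sin(\tfrac\pi2\kappa)\sum_{m\in2\Z}(-1)^{m/2}G_1(m).
\]
Since $G_1$ vanishes at infinity, this is bounded by the total variation of $G_1$. The latter is $O(BN^{-1})$, because $|G_1'(y)|\les B\min(N^{-2},|y-\kappa|^{-2})$.
\end{proof}

\begin{lemma}\label{LEM:Gauss}
Let $Q\le N$ be a positive even integer with $\frac Q2\equiv n-1\pmod 2$. Let $W$ be a fixed compactly supported Lipschitz function on $\R^2$. Then
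\[
\bigg|\sum_{(\ell,j)\in\Z^2}(-1)^je^{-2\pi i(E_\ell+j^2)/Q}\,W\Big(\frac\ell N,\frac jN\Big)\bigg|=\frac{2N^2}Q\bigg|\int_{\R^2}W\bigg|+O(NQ).
\]
\end{lemma}

\begin{proof}
The oscillating factor is $Q$-periodic in each variable. Splitting $\Z^2$ into squares of side $Q$, we may replace this factor by its mean, and the Riemann sum by the integral, with an error $O(NQ)$. The mean is $Q^{-2}S(n-1)S(Q/2)$, where
\[
S(a)=\sum_{y\bmod Q}e^{-2\pi i(y^2+ay)/Q}.
\]
Expanding the square, we find
\[
|S(a)|^2=Q\sum_{y\in\{0,Q/2\}}e^{-2\pi i(y^2+ay)/Q}=Q\big(1+(-1)^{a+Q/2}\big).
\]
This equals $2Q$ for both values of $a$.
\end{proof}

\subsection{Probabilistic lemmas}

\begin{lemma}\label{LEM:sup}
Let $I$ be a fixed compact interval. Let $\Xi$ be a centered Gaussian field of class $C^1$ on $I\times M$. Suppose that $\E|\Xi|^2\le B^2$ and $\E|\nabla_{t,x}\Xi|^2\le K^2B^2$ at each point, where $K\ge1$. Then, for $d+1<p<\infty$,
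\[
\|\Xi\|_{L^p(\Omega;L^\infty(I\times M))}\les_pK^{(d+1)/p}B.
\]
\end{lemma}

\begin{proof}
Use the inequality $\|\Xi\|_{L^\infty}\les\|\Xi\|_{L^p}^{1-(d+1)/p}\|\Xi\|_{W^{1,p}}^{(d+1)/p}$ on $I\times M$, H\"older's inequality on $\Omega$, and the equivalence of Gaussian moments.
\end{proof}

Let $z(t)=e^{it\Delta}\phi$. Lemma \ref{LEM:sup} applies to $(\Pi_N-\Pi_{N/2})z$, with $B\sim N^{-s}$ and with $K$ a fixed power of $N$. Hence
\begin{equation}\label{zbd}
\Pi_Nz\to z\quad\text{in }C(I\times M),\text{ almost surely and in $L^p(\Omega)$ for all }p<\infty.
\end{equation}

\begin{lemma}[Carbery-Wright {\cite[Theorem 8]{CW}}]\label{LEM:CW}
Let $Y\neq0$ be an $L^2(\Omega)$-limit of polynomials of degree at most $D$ in finitely many of the variables $g_\nu,\cj{g_\nu}$. Then, for $0<\eps<1$,
\[
\PP\big(|Y|\le\eps\|Y\|_{L^2(\Omega)}\big)\le C_D\,\eps^{1/D}.
\]
\end{lemma}

The inequality in \cite{CW} is for real polynomials, with a constant independent of the number of variables. The version above follows by taking real or imaginary parts and passing to the limit.

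\section{Outline of the proof}\label{SEC:3}

\subsection{Reformulation}

With $z(t)=e^{it\Delta}u_0$, the equation \eqref{NLS} reads $u=z+\mu\I F(u)$. Its formal expansion is $u=z+\mu z_1+\mu^2z_2+\cdots$, where
\begin{equation}\label{Picard}
z_1=\I F(z),\qquad z_2=\I\big(F'(z)z_1\big).
\end{equation}
If $z$ is bounded, then $z_1$ and $z_2$ are continuous in time with values in $L^2$.

Now take $M=M_d$ and $u_0=\phi$. The eigenvalues of $M_d$ are integers, so $z$ is $2\pi$-periodic in time. By \eqref{zbd}, $z$ is almost surely bounded on $\R\times M_d$, and
\begin{equation}\label{z2bd}
\|z_2(t)\|_{L^2}\les t^2\|z\|_{L^\infty}^{4k+1},\qquad t\in\R.
\end{equation}

\subsection{The test functional}

Fix $0<\delta\le\frac1{10}$. For large dyadic $N$, choose an even integer $Q\in[N^\delta,N^\delta+4]$ with $\frac Q2\equiv n-1\pmod2$, and put $t_N=\pi/Q$. Fix a non-negative, non-zero $\beta\in C_c^\infty((1,4))$. Define
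\[
\kappa(\tau)=\sqrt{\tau+\rho^2}-\rho,\qquad H(\tau)=\beta\Big(\frac\tau{N^2}\Big)\sin\Big(\frac\pi2\kappa(\tau)\Big)e^{-it_N\tau}.
\]
Since $\kappa(E_m)=m$, the function $H$ vanishes at $E_m$ for every even $m$. It also vanishes for $\tau\le0$.

Let $h$ be the Schwartz function with $\int h(t)e^{-it\tau}dt=H(\tau)$. The derivative of order $A$ of $e^{it_N\tau}H(\tau)$ is $O(N^{-A})$. Hence, for every $A\in\N$,
\begin{equation}\label{h}
\|h\|_{L^2(\R)}\les N,\qquad|h(t)|\les_AN^2\big(N|t-t_N|\big)^{-A}.
\end{equation}
Fix $\chi\in C_c^\infty((\frac12,3))$ with $\chi=1$ on $[1,2]$. Let $x_*\in M_d$ be the image of (north pole, $0$). We define
\[
\LL_N(v)=\int_\R h(t)\,\big[\chi(N^{-1}\sqrt{-\Delta})v(t)\big](x_*)\,dt.
\]
Suppose that $\|v(t)\|_{L^2}$ grows at most polynomially in $t$. By \eqref{Bern}, \eqref{h}, and $t_N\ges N^{-1/10}$, the times $t\notin[0,2t_N]$ contribute $O(1)$ to $\LL_N(v)$. If every Sobolev norm of $v(t)$ grows at most polynomially, then $\LL_N(v)=O(1)$.

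\subsection{The main estimates}

The first proposition is deterministic and holds on any closed manifold.

\begin{proposition}\label{PROP:1}
Let $2k<q\le\infty$ and $a>0$. For every sufficiently large $r<\infty$, there exists $J=J(k,q,r,a)$ with the following property. Suppose that $0<T\le1$ and that $z=e^{it\Delta}u_0$ is bounded on $[0,T]\times M$. Suppose also that \eqref{NLS} has a solution in $X_T^{q,r}$ for $J+1$ distinct real values of $\mu$. Then there exist $U\in X_T^{q,r}$ and $C>0$ such that
\[
\|z_2(t)-U(t)\|_{L^2}\le Ct^a,\qquad0\le t\le T.
\]
\end{proposition}

\begin{proposition}\label{PROP:2}
Let $d\ge13$, $M=M_d$, $u_0=\phi$, and $0<s<\frac d4-3$. Then, for all large $N$,
\[
\|\LL_N(z_2)\|_{L^2(\Omega)}\ges N^{\frac d2-5-2s-\delta}.
\]
\end{proposition}

\subsection{Proof of Theorem \ref{THM:1} assuming Propositions \ref{PROP:1} and \ref{PROP:2}}

Set
\[
\eps_0=\frac d2-6-2s>0,\qquad\delta=\min\Big(\frac1{10},\frac{\eps_0}4\Big),\qquad a=\frac d{2\delta}.
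\]
Choose $r>2d/\eps_0$ large enough for Proposition \ref{PROP:1}, and let $J$ be the corresponding integer.

By \eqref{zbd}, $\LL_N(z_2)$ is an $L^2(\Omega)$-limit of polynomials of degree $4k+1$. We apply Lemma \ref{LEM:CW} with $\eps=N^{-\delta}$, and then the Borel-Cantelli lemma. Together with Proposition \ref{PROP:2}, this shows that almost surely
\begin{equation}\label{low}
|\LL_N(z_2)|\ges N^{1+\eps_0-2\delta}\ge N^{1+\eps_0/2}\qquad\text{for all large dyadic }N.
\end{equation}

Fix an outcome for which $z$ is bounded and \eqref{low} holds. Suppose that there are local solutions for $J+1$ values of $\mu$. Let $T\le1$ be a common existence time, and let $U$ be given by Proposition \ref{PROP:1}. For large $N$, we have $2t_N\le T$. By \eqref{Bern}, \eqref{z2bd}, \eqref{h}, and $q\ge2$,
\[
|\LL_N(z_2)|\les1+\int_0^{2t_N}|h(t)|\Big(N^{d/r}\|U(t)\|_{L^r}+N^{d/2}t_N^a\Big)dt\les N^{1+d/r}.
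\]
Since $d/r<\eps_0/2$, this contradicts \eqref{low}.\qed

\begin{proof}[Proof of Corollary \ref{COR}]
(i) Let $\Omega_\mu$ be the event that a local solution exists for the value $\mu$. For fixed $T$ and $B$, the pairs $(u_0,u)$ that solve \eqref{NLS} with $\|u\|_{L^q_tL^r_x}\le B$ form a closed subset of $L^2\times C([0,T];L^2)$. This follows from Fatou's lemma and \eqref{Hold} below. The projection of this set is analytic, so $\Omega_\mu$ is measurable. By Theorem \ref{THM:1}, the sum of $\PP(\Omega_\mu)$ over any finite set of $\mu$ is at most $J$. Hence $\PP(\Omega_\mu)>0$ for at most countably many $\mu$.

(ii) Suppose that a subsequence of $u_N$ is bounded in $L^\infty([0,T]\times M_d)$. By Gronwall's inequality, it is Cauchy in $C([0,T];L^2)$. Its limit is a bounded solution with data $\phi$, and Theorem \ref{THM:1} applies.
\end{proof}

\section{Interpolation in the coupling constant}\label{SEC:4}

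In this section, we prove Proposition \ref{PROP:1}. We write $X=X_T^{q,r}$. The notation $v=\mathcal O(t^a)$ means that $\|v(t)\|_{L^2}\le Ct^a$ on $[0,T]$, where $C$ may depend on the given solutions and on the values of $\mu$.

\subsection{A multilinear estimate}

Set
\[
\theta=\frac{4k}{r-2},\qquad\gamma=1-\frac{2k+\theta}q.
\]
We take $r$ so large that $\theta<1$, $\gamma>0$, and $\gamma/\theta>a$. This is possible because $q>2k$. Since $\frac12=\frac{2k}r+\frac{1-\theta}2+\frac\theta r$, H\"older's inequality gives
\begin{equation}\label{Hold}
\big\||w|^{2k}v\big\|_{L^2}\le\|w\|_{L^r}^{2k}\|v\|_{L^r}^\theta\|v\|_{L^2}^{1-\theta}.
\end{equation}
Applying H\"older's inequality in time, we obtain the following lemma.

\begin{lemma}\label{LEM:gain}
Let $v,w\in X$ and $a'\ge0$. If $v=\mathcal O(t^{a'})$ and $|G|\les|w|^{2k}|v|$, then $\I G=\mathcal O(t^{(1-\theta)a'+\gamma})$.
\end{lemma}

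\subsection{Proof of Proposition \ref{PROP:1}}

Define $a_0=0$, $n_0=0$, and
\[
a_{i+1}=(1-\theta)a_i+\gamma,\qquad n_{i+1}=(2k+1)n_i+1.
\]
The sequence $a_i$ increases to $\gamma/\theta$, and $a_{i+1}\le a_i+1$. Choose $i_*$ with $a_{i_*}\ge a$, and put $J=n_{i_*}$. Let $\mu_0,\dots,\mu_J$ be the given values, and let $u^{\mu_0},\dots,u^{\mu_J}\in X$ be corresponding solutions.

We claim that for each $0\le i\le i_*$ there is a polynomial $U(\mu)=\sum_j\mu^jU_j$, of degree at most $n_i$ and with coefficients in $X$, such that
\begin{align}
&u^{\mu_l}-U(\mu_l)=\mathcal O(t^{a_i})\qquad\text{for }0\le l\le J,\label{ind1}\\
&U_0-z,\quad U_1-z_1,\quad U_2-z_2\ =\ \mathcal O(t^{a_i}).\label{ind2}
\end{align}
The proposition follows by taking the coefficient $U_2$ at step $i_*$.

For $i=0$, we take $U(\mu)=z$. Suppose that $U$ has been constructed at a step $i<i_*$. For real $\mu$, put
\[
W(\mu)=z+\mu\,\I F(U(\mu)).
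\]
This is a polynomial in $\mu$ of degree at most $n_{i+1}$. By \eqref{Hold}, its coefficients $W_j$ lie in $C([0,T];L^2)$, although they need not lie in $X$. By the equation, \eqref{ind1}, and Lemma \ref{LEM:gain},
\begin{equation}\label{ind3}
u^{\mu_l}-W(\mu_l)=\mu_l\,\I\big(F(u^{\mu_l})-F(U(\mu_l))\big)=\mathcal O(t^{a_{i+1}}),\qquad0\le l\le J.
\end{equation}
The first three coefficients of $W$ satisfy $W_0=z$ and
\begin{align*}
W_1-z_1&=\I\big(F(U_0)-F(z)\big),\\
W_2-z_2&=\I\big((F'(U_0)-F'(z))U_1\big)+\I\big(F'(z)(U_1-z_1)\big).
\end{align*}
The last term is $\mathcal O(t^{a_i+1})$, by \eqref{ind2} and the boundedness of $z$. Lemma \ref{LEM:gain} applies to the other two terms, since $z,U_0,U_1\in X$. Thus
\begin{equation}\label{ind4}
W_0-z,\quad W_1-z_1,\quad W_2-z_2\ =\ \mathcal O(t^{a_{i+1}}).
\end{equation}

Let $\widetilde U$ be the Lagrange polynomial of degree at most $n_{i+1}$ with $\widetilde U(\mu_l)=u^{\mu_l}$ for $0\le l\le n_{i+1}$. Its coefficients are linear combinations of the solutions, so they belong to $X$. The polynomial $\widetilde U-W$ has degree at most $n_{i+1}$. By \eqref{ind3}, it is $\mathcal O(t^{a_{i+1}})$ at $n_{i+1}+1$ distinct points. Therefore all its coefficients are $\mathcal O(t^{a_{i+1}})$. Together with \eqref{ind3} and \eqref{ind4}, this gives \eqref{ind1} and \eqref{ind2} for $\widetilde U$ at step $i+1$.\qed

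\section{The mean of the Picard iterate}\label{SEC:5}

In this section, we prove Proposition \ref{PROP:2}. Throughout, $M=M_d$ and $u_0=\phi$.

\subsection{Reduction to a deterministic source}

Write $z=g_0+\zeta$. The field $\zeta$ is independent of $g_0$, and its law is invariant under multiplication by a phase. The iterate $z_2$ is homogeneous of degree $2k+1$ in $z$ and of degree $2k$ in $\cj z$. Hence
\[
\E[z_2\,|\,g_0]=\sum_{i=0}^{2k}g_0|g_0|^{2(2k-i)}X_i
\]
for some deterministic functions $X_i$. Here $X_1$ is the expectation of the part of $z_2$ that is quadratic in $(\zeta,\cj\zeta)$, evaluated at $g_0=1$. The random variables $g_0|g_0|^{2j}$, $0\le j\le2k$, are linearly independent. Therefore
\begin{equation}\label{proj}
\|\LL_N(z_2)\|_{L^2(\Omega)}\ge\big\|\LL_N(\E[z_2\,|\,g_0])\big\|_{L^2(\Omega)}\ges|\LL_N(X_1)|.
\end{equation}

To compute $X_1$, we set $z=1+\zeta$ and use
\begin{align*}
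F'(1)w&=(k+1)w+k\cj w,\\
F''(1)(v,w)&=k(k+1)(vw+v\cj w+\cj vw)+k(k-1)\,\cj v\,\cj w.
\end{align*}
The parts of $z_1$ of degree $0$, $1$, and $2$ in $(\zeta,\cj\zeta)$ are
\[
w_0=-it,\qquad w_1=-i(k+1)t\zeta+k\eta,\qquad w_2=\tfrac12\I F''(1)(\zeta,\zeta).
\]
Here, by \eqref{Duh},
\[
\eta=\I\cj\zeta=\sum_{\nu\ge1}\frac{\cj{g_\nu}}{(1+\Ld_\nu)^{\alpha/2}}\,\frac{e^{-it\Ld_\nu}-e^{it\Ld_\nu}}{2\Ld_\nu}\,e_\nu.
\]
Let $\Gamma=\E|\zeta|^2=\sum_{\nu\ge1}(1+\Ld_\nu)^{-\alpha}e_\nu^2$, which does not depend on time. With $f$ as in \eqref{f}, we have
\[
\E[\zeta^2]=\E[\zeta\cj\eta]=0,\qquad\E[\zeta\eta]=\tfrac12\big(f(t)-f(0)\big).
\]
The quadratic part of $F'(z)z_1$ is
\[
F'(1)w_2+F''(1)(\zeta,w_1)+\tfrac12F'''(1)(\zeta,\zeta,w_0).
\]
The expectations of the first and third terms are linear combinations of $\I\Gamma$, $\cj{\I\Gamma}$, and $t\Gamma$. For the second term, we find
\[
\E\,F''(1)(\zeta,w_1)=k^2(k+1)\,\E[\zeta\eta]+k^2(k-1)\,\cj{\E[\zeta\eta]}.
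\]

The functions $\Gamma$ and $f(0)$ are smooth. Indeed, up to an additive constant, each equals $\frac12\big(K(y,y)+K(y,\iota y)\big)$ for $y\in\Sp^n\times\T$. Here $K$ is the kernel of a function of the Laplacian on $\Sp^n\times\T$ that is a pseudodifferential operator of order less than $-d$. The first term is constant by homogeneity. The second is smooth because $\iota$ has no fixed point.

Consequently,
\begin{equation}\label{X1}
\LL_N(X_1)=\frac{k^2(k+1)}2\LL_N(\I f)+\frac{k^2(k-1)}2\LL_N(\I\cj f)+O(1).
\end{equation}

\subsection{The zonal expansion}

The eigenfunctions of $M_d$ are spanned by the products $Y(\theta)e^{ijx}$, where $Y$ is a spherical harmonic of degree $\ell$ with $Y\circ R=(-1)^jY$. Such a product has eigenvalue $\Ld_{\ell,j}=E_\ell+j^2$. For fixed $(\ell,j)$, the kernel of the corresponding projection, restricted to the diagonal, is
\[
\tfrac12\big(D_\ell+(-1)^jD_\ell P_\ell(\theta\cdot R\theta)\big).
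\]
Thus, up to a function of $t$ alone,
\begin{equation}\label{fzonal}
f(t)=\frac12\sum_{\substack{\ell\ge0,\ j\in\Z\\(\ell,j)\ne(0,0)}}(-1)^jb(\Ld_{\ell,j})\,e^{-2it\Ld_{\ell,j}}D_\ell P_\ell(\theta\cdot R\theta).
\end{equation}
The series converges absolutely and uniformly. Functions of $t$ alone do not contribute to $\LL_N(\I f)$, since $\chi(0)=0$.

For even $m$, the function $Y_m$ is an eigenfunction on $M_d$, with $Y_m(x_*)=\sqrt{D_m}$. By \eqref{Duh} and $H(E_m)=0$,
\begin{equation}\label{LY}
\LL_N\big(\I(e^{-it\tau}Y_m)\big)=\chi\Big(\frac{\sqrt{E_m}}N\Big)\sqrt{D_m}\,\frac{H(\tau)}{\tau-E_m}.
\end{equation}
This vanishes for $\tau<0$. In view of \eqref{exp} and \eqref{fzonal}, we obtain
\begin{equation}\label{fbar}
\LL_N(\I\cj f)=0.
\end{equation}
In the same way,
\begin{equation}\label{Lf}
\LL_N(\I f)=\frac12\sum_{\ell,j}(-1)^je^{-2\pi i\Ld_{\ell,j}/Q}\,b(\Ld_{\ell,j})\,\beta\Big(\frac{2\Ld_{\ell,j}}{N^2}\Big)\,\Sigma(\ell,2\Ld_{\ell,j}),
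\end{equation}
where
\[
\Sigma(\ell,\tau)=\sum_{m\text{ even}}\chi\Big(\frac{\sqrt{E_m}}N\Big)\sqrt{D_m}\,C_{\ell,m}\,\frac{\sin(\frac\pi2\kappa(\tau))}{\tau-E_m}.
\]

\subsection{Proof of Proposition \ref{PROP:2}}

In \eqref{Lf}, only $N^2<\tau=2\Ld_{\ell,j}<4N^2$ contributes, so that $\ell,|j|\le2N$. In the sum $\Sigma$, only $\frac N4<m<3N$ contributes. Since $C_{\ell,m}=0$ for $m>2\ell$, we may also assume $\ell\ge\frac N8$. Thus Lemma \ref{LEM:C} applies.

Write $\kappa=\kappa(\tau)$. For even $m$, we have
\[
\frac{(-1)^{m/2}\sin(\frac\pi2\kappa)}{\tau-E_m}=\frac1{\kappa+m+2\rho}\cdot\frac{\sin(\frac\pi2(\kappa-m))}{\kappa-m}.
\]
The sum of the absolute values of these quantities over $\frac N4<m<3N$ is $O(N^{-1}\log N)$. Hence the error in Lemma \ref{LEM:C} contributes $O(N^{n+\rho-3-\frac15})$ to $\Sigma$.

For the main term, we apply Lemma \ref{LEM:sinc}, with $B\sim N^{\rho-1}$, to
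\[
G(y)=\mathbf 1_{y>0}\,\chi\bigg(\frac{\sqrt{y(y+2\rho)}}N\bigg)\frac{y^\rho\,V(y/2\ell)}{\kappa+y+2\rho}.
\]
The cutoff equals $1$ at $y=\kappa$, and $\kappa=\sqrt\tau+O(1)$. We conclude that
\begin{equation}\label{Sigma}
\Sigma(\ell,\tau)=c\,\ell^{n-2}\tau^{\frac{\rho-1}2}V\Big(\frac{\sqrt\tau}{2\ell}\Big)+O\big(N^{n+\rho-3-\frac15}\big).
\end{equation}

We now use $\Ld_{\ell,j}=\ell^2+j^2+O(N)$ and $2\alpha=n+1+2s$. With $y=(\ell/N,j/N)$, the formula \eqref{Sigma} gives
\begin{equation}\label{Wasy}
b(\Ld_{\ell,j})\,\beta\Big(\frac{2\Ld_{\ell,j}}{N^2}\Big)\,\Sigma(\ell,2\Ld_{\ell,j})=N^{\rho-6-2s}\big(W(y)+O(N^{-\frac15})\big),
\end{equation}
where
\[
W(y)=c\,\beta(2|y|^2)\,|y|^{\rho-2\alpha-3}\,(y_1)_+\,(y_1^2-y_2^2)_+^{\rho-1}.
\]
The function $W$ is Lipschitz, compactly supported, non-negative, and not identically zero. It vanishes for $y_1<\frac18$, so \eqref{Wasy} also holds for $0\le\ell<\frac N8$.

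Only $O(N^2)$ pairs $(\ell,j)$ are involved in \eqref{Lf}. By Lemma \ref{LEM:Gauss},
\[
|\LL_N(\I f)|=N^{\rho-4-2s}\bigg(\frac1Q\int_{\R^2}W+O\Big(\frac QN+N^{-\frac15}\Big)\bigg).
\]
Since $Q\sim N^\delta$ with $\delta\le\frac1{10}$, the first term dominates. Recalling that $\rho=\frac d2-1$, we obtain
\[
|\LL_N(\I f)|\ges N^{\frac d2-5-2s-\delta}.
\]
The exponent is positive. Proposition \ref{PROP:2} now follows from \eqref{proj}, \eqref{X1}, and \eqref{fbar}.\qed

\section{Local well-posedness for $s>\frac d4$}\label{SEC:6}

In this section, we prove Theorem \ref{THM:2}. As in \cite{Bri}, we evolve each dyadic block of the data by the equation linearized around the solution with lower frequency data. The coefficients of that equation are independent of the block.

\subsection{The decomposition}

Let $\sigma>\frac d2+2$ be a large integer, and set $\vartheta=\frac d{2\sigma}$ and $\sigma'=\frac\sigma{1-\vartheta}$. Since $s>\frac d4$, we can choose $\eps>0$ small and then $\sigma$ large so that
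\begin{equation}\label{par}
3\eps<s,\qquad\sigma'\vartheta\le\tfrac d2+\eps,\qquad(2s-6\eps)(1-\vartheta)>\tfrac d2+2\eps.
\end{equation}
We use the standard product and composition estimates in $H^\sigma\cap L^\infty$, together with
\begin{equation}\label{GN}
\|w\|_{L^\infty}\les\|w\|_{H^\sigma}^\vartheta\|w\|_{L^2}^{1-\vartheta}.
\end{equation}

Fix an integer $B\ge1$, on which the implicit constants may depend. If $\|\Pi_N\phi\|_{L^\infty}<B$, let $T_N$ be the largest time in $(0,1]$ up to which $|u_N|\le B$. Gronwall's inequality gives $\|u_N(t)\|_{H^\sigma}\les N^\sigma$ on $[0,T_N]$. In particular, $u_N$ exists on this interval, and $\|u_N(T_N)\|_{L^\infty}=B$ if $T_N<1$. We put $v_N(t)=u_N(\min(t,T_N))$. If $\|\Pi_N\phi\|_{L^\infty}\ge B$, we put $v_N=0$.

For $N\ge2$, let $\zeta_N$ be the solution on $[0,1]$ to
\begin{equation}\label{lin}
(i\partial_t+\Delta)\zeta_N=\mu F'(v_{N/2})\zeta_N,\qquad\zeta_N(0)=(\Pi_N-\Pi_{N/2})\phi.
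\end{equation}

\subsection{The linearized evolution}

Let $w$ solve the equation in \eqref{lin}, with $w(0)=\Pi_Nw(0)$ and $\|w(0)\|_{L^2}=1$. Then $\|w(t)\|_{L^2}\les1$ on $[0,1]$. By \eqref{GN} and Young's inequality,
\[
\|F'(v_{N/2})w\|_{H^\sigma}\les\|w\|_{H^\sigma}+N^\sigma\|w\|_{L^\infty}\les\|w\|_{H^\sigma}+N^{\sigma'}.
\]
Hence, by Gronwall's inequality, \eqref{GN}, and \eqref{par},
\begin{equation}\label{wbd}
\|w(t)\|_{H^\sigma}\les N^{\sigma'},\qquad\|w(t)\|_{L^\infty}\les N^{\frac d2+\eps}.
\end{equation}

We condition on the Gaussians $g_\nu$ with $\Ld_\nu\le N^2/4$. Then $\zeta_N$ is a real-linear function of $\zeta_N(0)$, which is a centered Gaussian vector in $L^2$ with covariance $O(N^{-d-2s})$. By \eqref{wbd}, the conditional variance of $\zeta_N(t,x)$ is $O(N^{-2s+2\eps})$. The conditional variance of its space-time gradient is bounded by a fixed power of $N$. Lemma \ref{LEM:sup}, with $p$ large, and the Borel-Cantelli lemma now give
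\begin{equation}\label{zetabd}
\|\zeta_N\|_{L^\infty([0,1]\times M)}\les N^{-s+3\eps}
\end{equation}
almost surely, with a random constant. We fix an outcome for which \eqref{zbd} holds and \eqref{zetabd} holds for every $B\in\N$. We then choose $B\ge\sup_N\|\Pi_N\phi\|_{L^\infty}+3$.

\subsection{The remainder term}

On $[0,\min(T_N,T_{N/2})]$, let $y_N=u_N-u_{N/2}-\zeta_N$. Then $y_N(0)=0$, and Taylor's formula gives
\[
|(i\partial_t+\Delta)y_N|\les|y_N|+|\zeta_N|^2.
\]
Thus $\|y_N\|_{L^2}\les N^{-2s+6\eps}$ by \eqref{zetabd}. We also have $\|y_N\|_{H^\sigma}\les N^{\sigma'}$ by \eqref{wbd}. It follows from \eqref{GN} and \eqref{par} that $\|y_N\|_{L^\infty}\les N^{-\eps}$. Hence there is $\eps'>0$ such that
\begin{equation}\label{diff}
\|u_N(t)-u_{N/2}(t)\|_{L^\infty}\le CN^{-\eps'},\qquad0\le t\le\min(T_N,T_{N/2}).
\end{equation}

Choose $N_0$ with $\sum_{N>N_0}CN^{-\eps'}\le1$. Then choose $T\in(0,1]$ such that $|u_{N_0}|\le B-2$ on $[0,T]\times M$. Let $N>N_0$, and suppose that $T_{N'}\ge T$ for $N_0\le N'<N$. By \eqref{diff}, we have $|u_N|\le B-1$ up to time $\min(T,T_N)$, which forces $T_N\ge T$. By induction, $T_N\ge T$ for all $N\ge N_0$.

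The estimate \eqref{diff} now shows that $u_N$ converges uniformly on $[0,T]\times M$. The limit solves \eqref{NLS} with data $\phi$. Uniqueness in $X_T^{2k,\infty}$ follows from Gronwall's inequality for the $L^2$-norm of the difference of two solutions. This proves Theorem \ref{THM:2}.\qed

\end{document}
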